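\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}\newcommand{\bH}{\mathbb H}\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}\newcommand{\sH}{\mathsf H}
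\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\GH}{\pi_{\mathrm{GH}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}\newcommand{\tld}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\Fil}{Fil}

\title[Inertial mod-$p$ local-global compatibility]{Microlocalization on the Lubin--Tate tower and an inertial mod-$p$ local-global compatibility result}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rbar$ be an absolutely irreducible $n$-dimensional mod-$p$ Galois representation which is automorphic for a definite unitary group. Let $K$ be the completion of the base field at a split place above $p$, and let $\pi(\rbar)$ be the representation of $\GL_n(K)$ on the Hecke eigenspace of $\rbar$. We prove that the restriction of $\pi(\rbar)$ to $\GL_n(\cO_K)$ determines the restriction of $\rbar$ to the inertia group of $K$. More generally, the restriction of $\pi(\rbar)$ to any open subgroup determines $\rbar$ on an explicit open subgroup of the Weil group. No condition is imposed on $K$ or on the local Galois representation.
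\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and the main result}\label{sub:main}
Let $p$ be a prime, $K/\Q_p$ a finite extension and $n\geq2$. In the classical local Langlands correspondence, the action of $\GL_n(\cO_K)$ on a representation of $\GL_n(K)$ determines the action of inertia on its parameter. We prove the corresponding statement for the representations which are expected to realize a mod-$p$ correspondence.

We use the global context of \cite{LLMPQ}. Let $F/F^+$ be a CM extension, with $F^+\neq\Q$, in which the places above $p$ split. Let $\mathbf G_{/F^+}$ be a definite unitary group in $n$ variables which splits over $F$. Fix a place $\tld v\mid p$ of $F$, lying above $v$, with $F_{\tld v}=K$, so that $\mathbf G(F_v^+)\cong\GL_n(K)$. For a compact open subgroup $U^v\leq\mathbf G(\mathbb A_{F^+}^{\infty,v})$ and a finite field $\F$ of characteristic $p$, put
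\[
\cS=\mathbf G(F^+)\backslash\mathbf G(\mathbb A_{F^+}^\infty)/U^v,\qquad \cA=C^\infty(\cS,\F).
\]
Let $\bT$ be the Hecke algebra over $W(\F)$ generated by the spherical operators at almost all split places. A continuous representation $\rbar:G_F\to\GL_n(\F)$ gives a maximal ideal $\fm\subset\bT$. We set $\pi(\rbar)=\cA[\fm]$ and $\rhobar=\rbar|_{G_K}$. We consider two questions.
\begin{enumerate}[label=(\Alph*)]
\item Can $\rhobar$ be recovered from $\pi(\rbar)$?
\item How much of $\rhobar$ can be recovered from the restriction of $\pi(\rbar)$ to an open subgroup?
\end{enumerate}
For an open subgroup $J\subseteq K^\times$, let $W_J$ be its preimage under the reciprocity map $W_K\to K^\times$.

\begin{thm}\label{thm:main}
Let $(F,\mathbf G,U^v,\rbar)$ and $(F',\mathbf G',U'^{v'},\rbar')$ be two sets of global data as above, with the same $n$, $K$ and $\F$. Assume that $\rbar$ and $\rbar'$ are absolutely irreducible and that $\pi(\rbar)\neq0$. Let $J\subseteq K^\times$ be an open subgroup, and let $H\subseteq\GL_n(K)$ be an open subgroup containing $\diag(1,\dots,1,J)$. If
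\[
\pi(\rbar)^{\oplus a}|_H\cong\pi(\rbar')^{\oplus a'}|_H
\]
for some $a,a'\geq1$, then $\rhobar|_{W_J}\cong\rhobar'|_{W_J}$.
\end{thm}

Every open subgroup $H$ satisfies the hypothesis for some $J$. The main special cases are the following, where ``determines'' has the meaning given by the theorem.

\begin{cor}\label{cor:main}
Assume that $\rbar$ is absolutely irreducible and that $\pi(\rbar)\neq0$.
\begin{enumerate}[label=(\roman*)]
\item The $\GL_n(K)$-representation $\pi(\rbar)$ determines $\rhobar$.
\item Its restriction to $\GL_n(\cO_K)$, or even to an Iwahori subgroup, determines $\rhobar|_{I_K}$.
\item For $b\geq1$, its restriction to $1+\varpi_K^b\mathrm M_n(\cO_K)$ determines the restriction of $\rhobar$ to the inertia group of the $b$-th Lubin--Tate extension of $K$.
\end{enumerate}
\end{cor}

\begin{rmk}
No semisimplification is taken, so the action of wild inertia is recovered. In (ii), $I_K$ cannot be replaced by a larger subgroup of $W_K$, as one sees by twisting $\rbar$ by characters unramified at $\tld v$. We do not treat reducible $\rbar$. Nor do we treat the converse question of whether $\rhobar$ determines $\pi(\rbar)$, which is discussed in \cite{BHHKMSS}.
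\end{rmk}

\subsection{Previous results}
Le, Le Hung, Morra, Park and Qian \cite[Theorem 1.1.1]{LLMPQ} prove Corollary~\ref{cor:main}(i) when $K$ is unramified, $U^v$ is sufficiently small, $\rbar(G_{F(\zeta_p)})$ is adequate, and $\pi(\rbar)$ contains a $5n$-generic Fontaine--Laffaille Serre weight. Their work extends that of Breuil--Diamond \cite{BD}, Park--Qian \cite{PQ} and others. In their argument, the action of $\GL_n(\cO_K)$ places $\rhobar$ in one of finitely many strata. The position within the stratum is found with normalized Hecke operators, which use the action of elements outside $\GL_n(\cO_K)$.

Scholze \cite{Sch} answers Question (A) for $n=2$, in a quaternionic setting, by means of the Lubin--Tate tower. Liu \cite{Liu} and Liu--Qian \cite{LQ} extend this to $n>2$. They assume, among other things, that $\rhobar$ is multiplicity free and that completed homology is flat over the Hecke algebra.

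For $\GL_2(\Q_p)$, $p>3$ and generic representations, Dotto \cite{Dot} relates restriction to parahoric subgroups with restriction to inertia. He attributes the problem to Caraiani--Emerton--Gee--Geraghty--Pa\v sk\=unas--Shin and to Dospinescu.

\subsection{Main ingredients in the proof}
Let $D$ be the central division algebra of invariant $1/n$ over $K$. Scholze attaches to a representation $\pi$ a $D^\times$-equivariant sheaf $\cF_\pi$ on $\bP^{n-1}$. Near a given point this sheaf depends only on $\pi|_H$. Its cohomology, where one expects to find $\rhobar$, depends on all of $\pi$.

\subsubsection{Stationary phase}
We twist $\cF_\pi$ by a character of a small subgroup of $D^\times$. The character is defined by a Higgs field on the Fargues--Fontaine curve, and it has coefficients in a valuation ring of characteristic $p$ on which inertia acts trivially. We show that the twisted cohomology comes from a neighbourhood of the hyperplanes preserved by the Higgs field. We choose a regular nilpotent field, which preserves only one hyperplane. The twisted cohomology is then computed on an arbitrarily small ball (Theorem~\ref{thm:phase}).

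\subsubsection{The functor $\mu$}
This twist corresponds to a microlocal completion $\cK$ of an Iwasawa algebra of $D^\times$. We obtain a contravariant right exact functor $\mu$ from admissible representations to finitely generated $\cK$-modules with an action of $W_K$. When inertia acts through a finite quotient, the action of $W_J$ on $\mu(\pi)$ depends only on $\pi|_H$, up to multiplicity (Theorem~\ref{thm:local}). The nilpotence of the Higgs field is used again to show that $\mu$ kills no Hecke eigenspace (Theorem~\ref{thm:nonzero}).

\subsubsection{Conclusion}
By $p$-adic uniformization, $\mu(\pi(\rbar))$ is a sum of copies of a fixed twist of $\rhobar$ or of its dual (Proposition~\ref{prop:typic}). The multiplicity space is a nonzero noetherian module, and so it can be cancelled.

The use of uniformization and of typic modules is due to Scholze \cite{Sch}. The stationary phase estimate is a characteristic $p$ counterpart of geometric Sen theory \cite{Pan,RC} and of the rank one $p$-adic Simpson correspondence \cite{Heu}. The algebras $\cK$ are variants of those in \cite{ST,JN}. The choice of a regular nilpotent field is suggested by the role of the global nilpotent cone in geometric Langlands theory; Higgs bundles on the Fargues--Fontaine curve are studied in \cite{Fong}. The conjugation argument in \S\ref{sub:nonzero} is in the spirit of Rodier \cite{Rod}.

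\subsection{Overview of the paper}
In \S\ref{sec:prel} we state the results that we quote. In \S\ref{sec:geo} we construct the Higgs field and prove the stationary phase theorem. In \S\ref{sec:mu} we study $\mu$. In \S\ref{sec:lgc} we prove Theorem~\ref{thm:main}.

\subsection{Notation}
Let $C$ be a completed algebraic closure of $K$, with residue field $k$ and tilt $C^\flat$. Let $\varepsilon\in C^\flat$ be a compatible system of primitive $p$-power roots of unity. Put $G=\GL_n(K)$. For $m\geq2$, put
\[
G_m=1+p^m\mathrm M_n(\cO_K),\qquad \Gamma_m=1+p^m\cO_D,\qquad \Lambda_m=\F_p[\![\Gamma_m]\!].
\]
The groups $G_m$ and $\Gamma_m$ are uniform of dimension $d=n^2[K:\Q_p]$. Representations over $\F$ are regarded as representations over $\F_p$, and the action of $\F$ is carried along by functoriality. We abbreviate ``quasi-compact'' to ``qc''.

\section{Preliminaries}\label{sec:prel}

\subsection{Coefficient fields}
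Let $C'$ be a completed algebraic closure of $k(\!(\tau)\!)$, with $\val(\tau)=1$. Normalize the valuation of $C^\flat$ so that its value group meets $\Q$ only in $0$.

\begin{lemma}\label{lem:field}
There are a complete algebraically closed valued field $L$, containing $C'$ and $C^\flat$ over $k$, and a group $\cG$ of isometric automorphisms of $L$ with the following properties. Restriction to $C^\flat$ gives a surjection $\cG\to I_K$, and the preimage of every open subgroup of $I_K$ has fixed field $C'$.
\end{lemma}
\begin{proof}
The $k$-vector space $C'$ has a dense subspace with a countable basis $(e_i)$ whose members have distinct valuations. An element of $L_0=C'\hot_kC^\flat$ is uniquely a convergent sum $\sum e_ic_i$ with $c_i\in C^\flat$, and the nonzero terms have distinct valuations. So every nonzero element has an invertible dominant term, and $L_0$ is a perfect complete valued field.

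Let $I_K$ act through the $c_i$. By the Ax--Sen--Tate theorem, the invariants in $C$ of an open subgroup form a discretely valued field. Hence its invariants in $C^\flat$ are $k$, and its invariants in $L_0$ are $C'$. Let $L$ be a completed algebraic closure of $L_0$, and let $\cG$ consist of all isometric extensions to $L$ of elements of $I_K$. The kernel of $\cG\to I_K$ has fixed field $L_0$, again by Ax--Sen--Tate.
\end{proof}

Unless stated otherwise, spaces are v-sheaves over $\mathrm{Spd}\,L$, and rigid spaces are over the untilt $L^\sharp\supset C$. We write $\cO^+$ for the integral structure sheaf in characteristic $p$ and $\cO^{\sharp+}$ for its untilt. ``Almost'' refers to the maximal ideal of $\cO_L$.

\subsection{The Lubin--Tate tower}
We refer to \cite{FF}, \cite[Chapter II]{FS} and \cite[\S\S6--7]{SW} for the facts in this subsection.

Let $X'$ be the relative Fargues--Fontaine curve for $\Q_p$, and let $X=X'\otimes_{\Q_p}K$. The untilt defines Cartier divisors $\infty\subset X$ and $\infty'\subset X'$. The map $u\mapsto\log[u]$ identifies $1+\cO^{\circ\circ}$ with the sheaf of global sections of $\cO_{X'}(1)$; we write $\mathrm e$ for its inverse. We trivialize $\cO_{X'}(1)$ at $\infty'$ so that $\log[u]$ has value $\log u^\sharp$. The section $t=\log[\varepsilon]$ has divisor $\infty'$. Let $\omega$ be the pullback of $\cO_{X'}(1)$ to $X$, which has degree $[K:\Q_p]$.

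The sections of $\cO_X(1)$ over $L$ vanishing at $\infty$ form a line $Kt_K$. The group $\cG$ acts on it through the Lubin--Tate character $\kappa:I_K\to\cO_K^\times$.

Let $\cE=\cO_X(1/n)$, with endomorphism algebra $D$ and fibre $\cE_\infty$. Its sheaf of global sections $\bH$ is a perfectoid open unit disc. By a \emph{ball} $\cB\subset\bH^n$ we mean the $n$-th power of a closed disc centred at $0$. A ball is an $(\cO_D,\mathrm M_n(\cO_K))$-bimodule. The $p^j\cB$ exhaust $\bH^n$ and form a basis of neighbourhoods of $0$.

The Lubin--Tate space at infinite level is the locally closed subspace $\cM\subset\bH^n$ of injections $x:\cO_X^n\to\cE$ whose cokernel is a line bundle on $\infty$. Let $\bP$ be the space of hyperplanes in $\cE_\infty$, and let $\Omega\subset\mathbb G_m^{n-1}$ be Drinfeld's space. Write $\GH(x)$ for the image of $x(\infty)$, and $z(x)$ for the generator of its kernel with last coordinate $1$. Then $\GH:\cM\to\bP$ is a $G$-torsor and $z:\cM\to\Omega$ is a $D^\times$-torsor. The quotients of $\cM$ by compact open subgroups of $G$ or $D^\times$ are rigid spaces, \'etale over $\bP$ or $\Omega$ respectively.

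Put $\ell_z(y)=y(\infty)z$. Dualizing $x$ and tensoring with $\cE$ gives an exact sequence of v-sheaves
\begin{equation}\label{eq:seq}
0\longrightarrow D\xrightarrow{A\mapsto Ax}\bH^n\xrightarrow{\ \ell_{z(x)}\ }\cE_\infty\longrightarrow0.
\end{equation}
In particular, the fibre of $\cM$ over $z$ consists of the nowhere zero sections of $\ker\ell_z$.

\subsection{Scholze's functor}
A smooth $\F_p$-representation $\pi$ of $G$ descends along $\GH$ to a sheaf $\cF_\pi$ on $\bP_C$, equivariant for $D^\times\times W_K$.

\begin{thm}[{\cite[Theorem 3.2]{Sch}}; see also \cite{HM}]
If $\pi$ is admissible, then $R\Gamma(\bP_C,\cF_\pi)$ is a bounded complex of smooth $D^\times$-representations with admissible cohomology. It is unchanged when $C$ is replaced by $L^\sharp$, and the map
\[
R\Gamma(\bP,\cF_\pi)\otimes\cO_{L^\sharp}/p\longrightarrow R\Gamma(\bP,\cF_\pi\otimes\cO^{\sharp+}/p)
\]
is an almost isomorphism.
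\end{thm}

The Pontryagin dual of $R\Gamma(\bP_C,\cF_\pi)$ is therefore a perfect complex $P(\pi)$ of $\Lambda_m$-modules, which we grade homologically.

Let $Q$ be an $L$-Banach representation of $\Gamma_m$ with a stable bounded open lattice $Q^+$ such that each $Q^+/\tau^e$ is smooth. For a $\Gamma_m$-stable qc open $U\subset\bP$, put
\[
\sH^i_+(U,\pi,Q^+)=H^i\Big(R\varprojlim_eR\Gamma\big([U/\Gamma_m],\cF_\pi\otimes Q^+\otimes_{\cO_L}\cO^+/\tau^e\big)\Big),
\]
and put $\sH^i(U,\pi,Q)=\sH^i_+(U,\pi,Q^+)[1/\tau]$. The latter group is functorial for bounded equivariant maps in $Q$. By tilting and d\'evissage, the theorem gives for admissible $\pi$ a natural almost isomorphism
\begin{equation}\label{eq:comp}
H^i\big(\Hom_{\Lambda_m}(P(\pi),Q^+)\big)\longrightarrow\sH^i_+(\bP,\pi,Q^+).
\end{equation}
It is compatible with semilinear actions of $\cG$ on $Q$, where $\cG$ acts on $P(\pi)$ through $I_K$.

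\subsection{Shimura varieties}\label{sub:sh}
Fix global data as in \S\ref{sub:main}. There is an inner form of $\mathbf G$ which is $D^\times$ at $v$, has signature $(1,n-1)$ at one real place, and agrees with $\mathbf G$ elsewhere. Let $\Sh_m$ be its Shimura variety of level $U^v\Gamma_m$ over $F$. It is smooth and projective of dimension $n-1$. Its complex points are a union of compact ball quotients, so its Euler characteristic is nonzero. Put $\tld H_i=\varprojlim_mH_i(\Sh_{m,\overline F},W(\F))$. We use three known results.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} \emph{Uniformization.} There are compatible isomorphisms
\[
\Sh_{m,C}^{\mathrm{ad}}\cong(\cS\times\cM_C/\Gamma_m)/G,
\]
equivariant for $W_K$, $D^\times$ and the Hecke correspondences. This is the content of the First and Second Main Theorems of \cite{Var}; see also \cite[Theorem 6.50]{RZ} and \cite[\S3]{Liu}. The statement in \cite{Var} is for similitude groups, and ours follows by restricting to the orbit of a connected component under the adelic unitary group. Consequently $P(\cA)$ is the chain complex of $\Sh_m$ with coefficients in $\F[\![\Gamma_m]\!]$.

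\item\label{S2} \emph{Galois representations.} Let $\cV$ be an irreducible algebraic representation of $\mathrm{Res}_{K/\Q_p}D^\times$ over $\overline\Q_p$ with regular highest weight. Then $\bT$ acts semisimply on $H_{n-1}(\Sh_m,W(\F)\otimes\cV)$, by Matsushima's formula. Each eigensystem $x$ has an associated representation $r_x:G_F\to\GL_n(\overline\Q_p)$. It is Hodge--Tate at $\tld v$, and its weights are given by the infinitesimal character of $\cV$, up to a fixed sign and shift. See \cite[Corollaire 5.3]{Lab} and \cite[Theorem 3.2.3]{CH}.

\item\label{S3} \emph{The Eichler--Shimura relation.} For almost all places $w$ of $F$ of degree one, $\mathrm{Frob}_w$ acting on $\tld H_i[1/p]$ is annihilated by the Hecke polynomial at $w$ \cite[\S1.4]{DvHKZ}. At $x$, this polynomial becomes the characteristic polynomial of $r_x^\dagger(\mathrm{Frob}_w)$. Here $r^\dagger$ is a cyclotomic twist of either $r$ or its dual. The operation $\dagger$ depends only on $n$ and on sign conventions, which we fix once for all global data.
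\end{enumerate}

\section{The geometry of $\cM$ and a Higgs field}\label{sec:geo}
In this section we construct characters of the groups $\Gamma_m$ and prove that the cohomology twisted by them is concentrated near one point of $\bP$.

\subsection{A nilpotent Higgs field}
We first work on the curve $X$ over $C'$. Semistable bundles of slope $\geq0$ are generically generated by global sections. Choose generically independent sections $x_1,\dots,x_{n-1}$ of $\cE$, and let $\cE_j$ be the subsheaf spanned by $x_1,\dots,x_j$. Proper subbundles of $\cE$ have degree $\leq0$. So $\cE_j$ is a subbundle, and $\cE/\cE_j\cong\cO_X(1/(n-j))$ has slope at most $\deg\omega$.

We can therefore choose nonzero maps $\eta_j:\cE/\cE_j\to\omega$ for $1\leq j\leq n-1$, with $\eta_j(x_{j+1})\neq0$ for $j\leq n-2$. Put
\[
\vartheta=\sum_{j<n}x_j\eta_j:\cE\longrightarrow\cE\otimes\omega.
\]
Now extend scalars to $L$, and let $o\in\bP(L^\sharp)$ be the fibre of $\cE_{n-1}$ at $\infty$. It is fixed by $\cG$. For $J\subseteq\cO_K^\times$, let $\cG_J\subset\cG$ be the preimage of $W_J=\kappa^{-1}(J)$.

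\begin{lemma}\label{lem:higgs}
\begin{enumerate}[label=(\roman*)]
\item The only hyperplane stable under $\vartheta(\infty)$ is $o$.
\item There is $x_n$ such that $x^0=(x_1,\dots,x_n)$ is a point of $\cM$ above $o$.
\item Let $H$ be a compact open subgroup containing $\diag(1,\dots,1,J)$. After replacing $x_n$ by $p^ax_n$ with $a\gg0$, we have $\sigma(x^0)\in x^0H$ for all $\sigma\in\cG_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
A nonzero section of a line bundle defined over $C'$ is, up to a scalar, a product of sections of $\cO_X(1)$ defined over $C'$. These factors are fixed by $\cG$, so they do not lie in $Kt_K$ and do not vanish at $\infty$. Apply this to the maps $\cE_{j+1}/\cE_j\to\omega$ induced by the $\eta_j$, where $\cE_n=\cE$. We find that $\vartheta(\infty)$ is regular nilpotent, which gives (i).

The modification of $\cE$ along $o$ is a trivial bundle containing $x_1,\dots,x_{n-1}$. Completing these to a basis gives (ii).

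The image of $x_n$ in $\cE/\cE_{n-1}\cong\cO_X(1)$ lies in $Kt_K$. Hence
\[
\sigma(x_n)=\kappa(\sigma)x_n+\sum_{i<n}b_i(\sigma)x_i,\qquad b_i(\sigma)\in K.
\]
Since $\sigma$ is an isometry, the sum lies in a closed disc of $\bH$ independent of $\sigma$. So the $b_i(\sigma)$ are bounded. Replacing $x_n$ by $p^ax_n$ multiplies them by $p^a$, which gives (iii).
\end{proof}

Write $\Tr$ for the trace from $X$ to $X'$, composed with the matrix trace when applied to a twisted endomorphism. Define homomorphisms
\[
f:\bH^n\to1+\cO^{\circ\circ},\quad f(y)=\mathrm e\Big(\Tr\sum_{j<n}\eta_j(y_j)\Big),
\qquad
\theta:D\to1+\fm_{C'},\quad\theta(A)=\mathrm e(\Tr(\vartheta A)).
\]
Fix a ball $\cB_0\ni x^0$, and multiply the $\eta_j$ by a power of $p$ so that $f(\cB_0)\subset1+\tau\cO^+$. Since $\eta_j$ kills $x_1,\dots,x_j$, we have
\begin{equation}\label{eq:f}
f(p^a\cB_0)\subset1+\tau^{p^a}\cO^+,\qquad f(Ax^0)=\theta(A),\qquad f(x^0b)=1
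\end{equation}
for $a\geq0$, $A\in D$ and upper triangular $b\in\mathrm M_n(K)$. It follows that $\theta_m(\gamma)=\theta(\gamma-1)$ is a character of $\Gamma_m/\Gamma_{2m}$ modulo $\tau^{p^{2m}}$, and that it is trivial modulo $\tau^{p^m}$.

\begin{defn}
Let $1\leq N<p^{m-1}$. An $L$-Banach representation $Q$ of $\Gamma_m$, with stable bounded open lattice $Q^+$, has \emph{type $(m,N)$} if $\Gamma_m$ acts on $Q^+/\tau^{Np^m}$ through $\theta_m$.
\end{defn}

\subsection{Flows on $\cM$}
We show that the tower $\cM\to\cM/\Gamma_m$ is approximately linear on small polydiscs.

\begin{lemma}\label{lem:flow}
Let $V_0\subset\cM$ be a qc open. There is an integer $c\geq0$ with the following property. Let $V\subset V_0$ be a qc open, let $m$ be large in terms of $V$, and let $\bD$ be the polydisc $p^{m+c}\mathrm M_n(\cO^{\sharp+})$. Then $V$ is stable under $\Gamma_m\times G_m$, and there is a morphism $\alpha:V/\Gamma_m\times\bD\to V/\Gamma_m$ such that:
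\begin{enumerate}[label=(\roman*)]
\item $\alpha(x,h^{-1}-1)=xh$ for $h\in G_{m+c}$, and in particular $\alpha(x,0)=x$;
\item for each geometric point $x$ of $V$, with $z=z(x)$, there is a $p^m\cO_D$-torsor
\[
\cT_x\subset\{(s,y)\in\bD\times\bH^n:\ \ell_z(y)=-x(\infty)sz\}
\]
over $\bD$, with $A$ acting by $y\mapsto y+Ax$, such that the pullback of $V/\Gamma_{2m}$ under $\alpha(x,\cdot)$ is isomorphic to $\cT_x/p^{2m}\cO_D$, equivariantly for $\gamma\mapsto\gamma-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a ball $\cB\supset V_0$. Choose a closed polydisc $\cL\subset\cE_\infty$ centred at $0$ which contains $y(\infty)sz(x)$ for all $y\in\cB$, $s\in\mathrm M_n(\cO^{\sharp+})$ and $x\in V_0$. By \eqref{eq:seq} and quasi-compactness, there is $b\geq0$ such that $V_0\cap p^b\cB=\emptyset$ and, as v-sheaves,
\begin{equation}\label{eq:b}
p^b\cL\subset\ell_{z(x)}(\cB),\qquad Dx\cap p^b\cB\subset\cO_Dx\qquad(x\in V_0).
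\end{equation}
The second inclusion follows from $V_0\cap p^b\cB=\emptyset$. Put $c=2b$. For large $m$, every point of $\cM$ congruent modulo $p^m\cB$ to a point of $V$ lies in $V$. For large $m$ and $s\in\bD$, the matrix $1+s$ also preserves the qc open $z(V_0)$, up to units of $\cO^{\sharp+}$.

Given $(x,s)\in V\times\bD$, put $z=z(x)$ and $z'=(1+s)z$. Then $\ell_{z'}(x)=x(\infty)sz$ lies in $p^{m+2b}\cL$. By \eqref{eq:b} there is, v-locally, $y'\in p^{m+b}\cB$ with $\ell_{z'}(x+y')=0$. The section $x'=x+y'$ is nowhere zero, so it lies in $\cM$ and hence in $V$. By \eqref{eq:b} it is unique up to $\Gamma_m$. Replacing $x$ by $\gamma x$ replaces $x'$ by $\gamma x'$, so $\alpha(x,s)=x'$ is well defined. For $s=h^{-1}-1$ we may take $x'=xh$, which proves (i).

Let $\cT_x$ consist of the solutions $(s,y)$ with $y\in p^m\cO_Dx+p^{m+b}\cB$. It is a $p^m\cO_D$-torsor by \eqref{eq:b}. We have
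\[
\ell_z(y')+x(\infty)sz=-y'(\infty)sz\in p^{2m+3b}\cL.
\]
So $y'$ is v-locally congruent modulo $p^{2m+2b}\cB$ to a point $y$ of $\cT_x$. For $\gamma\in\Gamma_m$ it follows that
\[
\gamma x'-x\equiv y+(\gamma-1)x\pmod{p^{2m+b}\cB}.
\]
By \eqref{eq:b}, this congruence determines the class of the right-hand side in $\cT_x/p^{2m}\cO_D$. This gives the isomorphism in (ii).
\end{proof}

\begin{cor}\label{cor:triv}
After enlarging $c$, still in terms of $V_0$ only, the group $G_{m+c}$ acts almost trivially on $H^i(V/\Gamma_m,\cO^+/\tau^e)$ for all $i$ and $e$.
\end{cor}
\begin{proof}
Let $\mathbb S$ be the rigid unit circle, and let $\tld{\mathbb S}=\{|u|=1\}$ be its perfectoid $\varepsilon^{\Z_p}$-cover. Fix $u_1\in C^\flat$ with $|u_1-1|\leq|\varepsilon-1|$ and $u_1^\sharp\neq1$. Enlarge $c$ by an integer at least the $p$-adic valuation of $u_1^\sharp-1$. For $h\in G_{m+c}$, the formula
\[
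s=\frac{u^\sharp-1}{u_1^\sharp-1}\,(h^{-1}-1)
\]
then maps $\mathbb S$ to the original polydisc $\bD$.

Pull a class $\xi$ back to $V/\Gamma_m\times\tld{\mathbb S}$ by means of $\alpha$. In the almost category it becomes a finite sum $\sum_{b\in\Z[1/p]}\xi_bu^b$ with $\xi_b\in H^i(V/\Gamma_m,\cO^+/\tau^e)$. Invariance under $u\mapsto\varepsilon u$ gives $(\varepsilon^b-1)\xi_b=0$, and hence $(u_1^b-1)\xi_b=0$. So the restrictions to $u=1$ and $u=u_1$ agree. These restrictions are $\xi$ and $h^*\xi$.
\end{proof}

\subsection{Stationary phase}
Fix $\varrho\in C^\flat$ with $|p|^{p/(p-1)}<|\varrho^\sharp|<|p|^{1/(p-1)}$, so that $|\varepsilon-1|<|\varrho|$. The map $u\mapsto\log u^\sharp$ makes $\tld\Delta=\{|u-1|\leq|\varrho|\}$ an $\varepsilon^{\Z_p}$-torsor over the rigid closed disc $\Delta$ of radius $|\varrho^\sharp|$. Let $\varsigma$ be the substitution $u\mapsto\varepsilon u$, and put $w=(u-1)/\varrho$.

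\begin{lemma}\label{lem:kummer}
There is a constant $c_1$ with the following property. Let $L_1/L$ be complete and algebraically closed, let $m\geq0$, and let $\chi\in1+\fm_{L_1}$ satisfy $|\log\chi^\sharp|\geq|p|^m$. Then $\chi\varsigma-1$ has an inverse up to $\tau^{c_1p^m}$ on $R=\cO_{L_1}\langle w^{1/p^\infty}\rangle$.
\end{lemma}
\begin{proof}
If $\val(\chi'-1)\geq p^a$, then $\chi'$ is the $p^a$-th power of an element of $1+\tau\cO_{L_1}$. Hence $|\log\chi'^\sharp|\leq|p|^{a-c_0}$ for a constant $c_0$. Since $\log(\chi\varepsilon^b)^\sharp=\log\chi^\sharp$, we get
\[
\val(\chi\varepsilon^b-1)<\delta:=p^{m+c_0+1}\qquad(b\in\Q_p).
\]
Choose $q\in p^\Z$ with $\delta<q\val((\varepsilon-1)/\varrho)\leq p\delta$, and put $R_q=\cO_{L_1}\langle w^q\rangle$. For $b\in[0,q)\cap\Z[1/p]$, the elements $u^b$ and the elements $(u-1)^b$ are bases of the same $\F_p$-vector space. So $R'=\widehat\bigoplus_bu^bR_q$ satisfies $\varrho^qR\subset R'\subset R$.

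We have $\varsigma(w^q)=w^q+u^q((\varepsilon-1)/\varrho)^q$. Thus $\varsigma$ preserves $R_q$ and is congruent there to the identity modulo $((\varepsilon-1)/\varrho)^q$. It follows that $\chi\varsigma-1$ acts on $u^bR_q$ as $\chi\varepsilon^b-1$ times an automorphism. So it has an inverse up to $\tau^\delta$ on $R'$, and up to $\tau^\delta\varrho^q$ on $R$.
\end{proof}

\begin{prop}\label{prop:van}
Let $V\subset\cM$ be a qc open with $o\notin\GH(V)$. There is a constant $c_2$ such that, for all large $m$, all $e\leq p^{2m}$ and all $i\leq2n$, the group $H^i(V/\Gamma_m,\theta_m\otimes\cO^+/\tau^e)$ is killed by $\tau^{c_2p^m}$.
\end{prop}
\begin{proof}
Put $Y=V/\Gamma_m$ and $\cF=\theta_m\otimes\cO^+/\tau^e$, and take $\alpha$ from Lemma~\ref{lem:flow}. The zero section splits the map $\alpha^*:H^i(Y,\cF)\to H^i(Y\times\bD,\alpha^*\cF)$. Consider the Leray spectral sequence of the projection $Y\times\bD\to Y$. The stalks of the higher direct images are the cohomology groups of the geometric fibres \cite[Proposition 2.6.1]{Hub}, and in the almost category it suffices to consider points of rank one. So it is enough to show that $H^*(\bD_{L_1},\alpha(x,\cdot)^*\cF)$ is killed by $\tau^{O(p^m)}$, uniformly in the geometric points $x\in V(L_1)$.

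The map $x^\vee=tx^{-1}:\cE\to\omega^{\oplus n}$ is regular, and it vanishes at the points above $\infty'$ other than $\infty$. At $\infty$ it has the form $z\phi$, where $z=z(x)$ and $\phi$ is a linear form with kernel $\GH(x)$. For $y\in\bH^n$, put $\Theta(y)=\Tr(\vartheta yx^\vee)$. This is a section of $\cO_{X'}(2)$, and it satisfies
\[
\Theta(Ax)=t\Tr(\vartheta A),\qquad\Theta(y)(\infty')=\phi\big(\vartheta(\infty)\ell_z(y)\big).
\]
On $\cT_x$, the value $\Theta(y)(\infty')$ is therefore the linear form
\[
\lambda_x(s)=-\phi\big(\vartheta(\infty)x(\infty)sz\big).
\]
The vectors $x(\infty)sz$ span $\GH(x)$, which is not stable under $\vartheta(\infty)$ by Lemma~\ref{lem:higgs}. So the coefficients of $\lambda_x$ are functions on $V$ with no common zero, and their maximum is bounded below. After a linear change of coordinates we thus have $\bD_{L_1}=\Delta\times\bD'$ and $\lambda_x(s)=\lambda s_1$, with $|\lambda|\geq|p|^{m+c'}$ for a constant $c'$ independent of $x$ and $m$.

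Choose $\chi\in1+\fm_{L_1}$ with $\log\chi^\sharp=-\lambda$. On $\cT_x\times_\Delta\tld\Delta$, the section $\Theta(y)+\log[\chi]\log[u]$ vanishes at $\infty'$. Hence
\[
\Phi(y,u)=\mathrm e\big((\Theta(y)+\log[\chi]\log[u])/t\big)
\]
is a unit of $\cO^+$, and $\Phi(y+Ax,\varepsilon^bu)=\theta(A)\chi^b\Phi(y,u)$. By Lemma~\ref{lem:flow}(ii), $\Phi$ trivializes $\alpha(x,\cdot)^*\cF$ over $\tld\Delta\times\bD'$. The cohomology in question is therefore almost that of the fibre of $\chi\varsigma-1$ on $R\otimes R\Gamma(\bD',\cO^+/\tau^e)$. Lemma~\ref{lem:kummer} gives the required bound.
\end{proof}

From now on, $B$ denotes a closed polydisc in $\bP$ centred at $o$, for the metric given by the standard basis of $\cE_\infty$. It is stable under $\cG$.

\begin{thm}\label{thm:phase}
Given $B$, there is $N(B)$ such that the following holds for all large $m$. For every smooth representation $\pi$ of $G$, every $Q$ of type $(m,N(B))$ and every $i<2n$, the restriction map
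\[
\sH^i_+(\bP,\pi,Q^+)\longrightarrow\sH^i_+(B,\pi,Q^+)
\]
has kernel and cokernel killed by a power of $\tau$.
\end{thm}
\begin{proof}
Write $\bP=B\cup U$, where $U$ is a qc open not containing $o$. By the Mayer--Vietoris sequence, it suffices to show that $\sH^i_+(U,\pi,Q^+)$ is killed by a power of $\tau$ for $i\leq2n$. The same argument will apply to $U\cap B$.

Choose a $G_2$-stable qc open $V\subset\cM$ with $\GH(V)=U$. Then $V/G_2\to U$ is an \'etale cover. Each term of its \v Cech nerve is a finite disjoint union of spaces $V'/H'$, where $V'$ is a finite intersection of $G$-translates of $V$ and $H'$ is a compact open subgroup. On $V'/\Gamma_m$ the sheaf $\cF_\pi$ is constant, and $Q^+/\tau^{Np^m}$ is a filtered colimit of sums of copies of $\theta_m\otimes\cO_L/\tau^{Np^m}$ when $Q$ has type $(m,N)$.

Apply Proposition~\ref{prop:van} to the finitely many $V'$ occurring in degrees $\leq2n$. The Hochschild--Serre and \v Cech spectral sequences show that the cohomology of $[U/\Gamma_m]$ with coefficients modulo $\tau^{Np^m}$ is killed by $\tau^{c_3p^m}$ in degrees $\leq2n$. Here $c_3$ is independent of $m$, $N$, $\pi$ and $Q$. Thus $\tau^{c_3p^m}\sH^i_+\subset\tau^{Np^m}\sH^i_+$. If $N>c_3$, the module $\tau^{c_3p^m}\sH^i_+$ is both $\tau$-divisible and derived $\tau$-complete, so it is zero.
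\end{proof}

Let $H$ be a compact open subgroup of $G$. Since $\cM/H\to\bP$ is \'etale, over any small enough $B$ it has a unique section through $x^0H$. Let $V_{B,H}\subset\cM$ be the preimage of this section. It is a qc open and an $H$-torsor over $B$. As $B$ shrinks, it is eventually contained in any given neighbourhood of $x^0H$. For large $m$ it is stable under $\Gamma_m$, and
\begin{equation}\label{eq:BH}
[B/\Gamma_m]=[V_{B,H}/(\Gamma_m\times H)].
\end{equation}
So the groups $\sH^i(B,\pi,Q)$ depend only on $\pi|_H$. They form a $\delta$-functor on smooth representations of $H$.

\section{The functor $\mu$}\label{sec:mu}
In this section we define $\mu$ and prove its three main properties. The phrase ``$(m,N)$ is large'' means that $N$ is large and that $m$ is large in terms of $N$.

\subsection{Microlocal algebras}
Let $1\leq N<p^{m-1}$, and let $\gamma_1,\dots,\gamma_d$ be an ordered basis of $\Gamma_m$. Choose a finite extension $E\subset C'$ of $k(\!(\tau)\!)$ and elements $\chi_i\in\cO_E$ with $\chi_i\equiv\theta_m(\gamma_i)$ modulo $\tau^{Np^m}$. Put $\beta_i=\gamma_i-\chi_i$. Every element of $\cO_E[\![\Gamma_m]\!]$ is uniquely a sum $\sum_\nu c_\nu\beta^\nu$ of ordered monomials with $c_\nu\in\cO_E$. Set
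\[
\mathrm{wt}\Big(\sum c_\nu\beta^\nu\Big)=\min_\nu\big(\val(c_\nu)+Np^m|\nu|\big).
\]

\begin{lemma}
The function $\mathrm{wt}$ is a valuation. The completion $\cK=\cK_{m,N}$ of $\cO_E[\![\Gamma_m]\!][1/\tau]$ is a left and right noetherian Banach algebra, which is a domain and contains $\Lambda_m$.
\end{lemma}
\begin{proof}
Let $\Fil^l$ be the closed span of the products $c\beta_{i_1}\cdots\beta_{i_j}$, in any order, with $\val(c)+Np^mj\geq l$. This is a ring filtration. We have $\gamma-1\in\Fil^{p^m}$ for $\gamma=\gamma_i$, and hence for all $\gamma\in\Gamma_m$. A commutator in $\Gamma_m$ lies in $\Gamma_{2m}$, so it is a $p^m$-th power. Therefore $[\beta_i,\beta_j]\in\Fil^{p^{2m}}$, and $p^{2m}>2Np^m$.

By successive approximation, $\Fil^l$ is topologically spanned by the ordered monomials of weight $\geq l$. So $\Fil^l=\{\mathrm{wt}\geq l\}$, and the graded ring is a commutative polynomial ring over $k$ in a uniformizer of $E$ and the $\beta_i$. All the assertions follow.
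\end{proof}

Let $\cK^+$ be the unit ball of $\cK$. Finitely generated $\cK$-modules $M$ are canonically Banach spaces, and we write $M_L=M\hot_EL$. A \emph{Banach $\cK_L$-module} is an $L$-Banach space with a bounded action of $\cK_L$. Any $\cK^+$-stable lattice in it makes it a representation of type $(m,N)$.

\begin{defn}
For an admissible representation $\pi$ of $G$, put
\[
\mu_i(\pi)=H_i(\cK\otimes_{\Lambda_m}P(\pi)),\qquad\mu(\pi)=\mu_{n-1}(\pi).
\]
These are finitely generated $\cK$-modules with a commuting action of $W_K$.
\end{defn}

\subsection{Exactness}
\begin{prop}\label{prop:exact}
Let $(m,N)$ be large.
\begin{enumerate}[label=(\roman*)]
\item If $\Pi\neq0$ is a direct summand of $\cA$, then $\mu_i(\Pi)=0$ for $i\neq n-1$, and $\mu(\Pi)$ is a nonzero projective $\cK$-module.
\item For every admissible $\pi$, we have $\mu_i(\pi)=0$ for $i<n-1$. Hence $\mu$ takes left exact sequences to right exact sequences, and for Banach $\cK_L$-modules $Q$ we have
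\begin{equation}\label{eq:rep}
\sH^{n-1}(\bP,\pi,Q)=\Hom_\cK(\mu(\pi),Q).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
The torsion-free group $H=G_2$ acts freely on $\cS$ with finitely many orbits. So $\cA|_H$ and $\Pi|_H$ are nonzero finite sums of copies of $C^\infty(H,\F_p)$. Fix a small $B$, and take $(m,N)$ as in Theorem~\ref{thm:phase}.

Choose a qc open $V'\supset V_{B,H}$, stable under $\cO_D^\times\times H$, such that $V'/\cO_D^\times$ is a finite disjoint union of standard affinoids of $\Omega$. For $Q$ of type $(m,N)$, the isomorphism $\sH^i(\bP,\cA,Q)\to\sH^i(B,\cA,Q)$ factors through the cohomology of $[V'/(\Gamma_m\times H)]$. This cohomology is a sum of copies of that of $V'/\Gamma_m$ with coefficients in $Q\hot\cO$. Extracting $p$-power roots of the coordinates of $\Omega$ gives an affinoid perfectoid $\Z_p^{n-1}$-cover of $V'/\Gamma_m$. So these groups vanish for $i>n-1$. Since $P(\cA)$ lies in degrees $[0,2n-2]$ by \ref{S1}, we obtain
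\begin{equation}\label{eq:artin}
H^i\big(\Hom_{\Lambda_m}(P(\cA),Q)\big)=0\qquad(i>n-1).
\end{equation}

Everything in \S\ref{sec:geo} applies equally to $-\vartheta$. So \eqref{eq:artin} also holds for $\cK_L$ with $\gamma$ acting by right multiplication by $\gamma^{-1}$. Poincar\'e duality on $\Sh_m$ then gives $\mu_i(\cA)=0$ for $i<n-1$. Here and below, vanishing descends from $L$ to $E$ because $E$ is a direct summand of the Banach space $L$.

Thus $\cK\otimes P(\cA)$ is equivalent to a bounded complex of finitely generated projective modules in degrees $\geq n-1$. If its top degree exceeds $n-1$, then \eqref{eq:artin}, applied to the top term, shows that the top differential is split injective. So the complex is equivalent to a projective module in degree $n-1$. This module is nonzero because $\Sh_m$ has nonzero Euler characteristic. As $\sH^{n-1}(B,-,\cK_L)$ depends only on the restriction to $H$, it is nonzero on $\Pi$ as well. This proves (i).

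By (i), $\sH^i(B,C^\infty(H,\F_p),Q)=0$ for $i<n-1$ and every Banach $\cK_L$-module $Q$. Every admissible representation of $H$ embeds in a finite sum of copies of $C^\infty(H,\F_p)$, with admissible quotient. By induction on $i$, the same vanishing holds for all admissible representations of $H$. If $i<n-1$ were minimal with $\mu_i(\pi)\neq0$, we would get $\Hom_\cK(\mu_i(\pi),Q)=\sH^i(\bP,\pi,Q)=0$ for $Q=\mu_i(\pi)_L$, which is absurd. This proves (ii).
\end{proof}

\subsection{Non-vanishing}\label{sub:nonzero}
Let $\Pi\neq0$ be a direct summand of $\cA$. Let $Y_1,\dots,Y_s$ be commuting, locally nilpotent $G$-endomorphisms of $\Pi$. Let $\fa$ be the ideal they generate in $\F_p[Y_1,\dots,Y_s]$.

\begin{lemma}\label{lem:nil}
There is a constant $c_4$ such that $\fa^{c_4p^a}$ kills $\Pi^{G_a}$ for all $a\geq2$.
\end{lemma}
\begin{proof}
Let $M$ be the dual of $\Pi$, and let $\mathfrak n$ be the augmentation ideal of $\F_p[\![G_2]\!]$. Since $\Pi^{G_2}$ is finite, $\fa^bM\subset\mathfrak nM$ for some $b$. Hence $\fa^{bj}M\subset\mathfrak n^jM$ for all $j$. Finally, $\mathfrak n^{dp^a}$ maps to zero in $\F_p[G_2/G_a]$.
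\end{proof}

The next proposition says that $\fa$ acts with arbitrarily small spectral radius once the microlocalization is fine enough.

\begin{prop}\label{prop:small}
Let $l\geq1$. There is a polydisc $B$ such that, for large $(m',N')$ and every $Q'$ of type $(m',N')$, there is $\nu\geq1$ with the following property. The image $\mathsf L$ of $\sH^{n-1}_+(B,\Pi,Q'^+)$ in $\sH^{n-1}(B,\Pi,Q')$ satisfies $\fa^\nu\mathsf L\subset\tau^{l\nu+1}\mathsf L$.
\end{prop}
\begin{proof}
Fix a qc open $V_0\ni x^0$, and let $c$ be its constant from Corollary~\ref{cor:triv}. Choose $i$ with $p^i>2lc_4$, and put $j=ni+c$. Choose an open subgroup $H\subset G_2$ and a polydisc $B$ such that
\[
V=V_{B,H}\subset V_0\cap(x^0+p^j\cB_0).
\]
Take $N'\geq p^j$ and $m'$ large, and put $e=p^{m'+j}$. For $x\in V$, $\gamma\in\Gamma_{m'}$ and $h\in G_{m'}$, \eqref{eq:f} gives
\[
f(\gamma x)\equiv\theta_{m'}(\gamma)f(x),\qquad f(xh)\equiv f(x^0(h-1))f(x)\pmod{\tau^e}.
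\]
Let $H_0\subset G_{m'+c}$ be the subgroup of matrices whose entries below the diagonal are divisible by $p^{m'+j}$. The first congruence shows that $f$ trivializes $\theta_{m'}\otimes\cO^+/\tau^e$ on $V/\Gamma_{m'}$. By the second congruence and \eqref{eq:f}, this trivialization is $H_0$-equivariant. Corollary~\ref{cor:triv} now shows that $H_0$ acts almost trivially on
\[
\mathcal W=H^{n-1}(V/\Gamma_{m'},Q'^+\otimes\cO^+/\tau^e).
\]

Since $\Pi|_H$ is a sum of copies of $C^\infty(H,\F_p)$, the Hochschild--Serre spectral sequence for \eqref{eq:BH} gives
\[
H^{n-1}\big([B/\Gamma_{m'}],\cF_\Pi\otimes Q'^+\otimes\cO^+/\tau^e\big)=(\Pi\otimes\mathcal W)^H.
\]
This module almost embeds in $\Pi^{H_0}\otimes\mathcal W$.

A diagonal conjugate of $G_{m'+j-i}$ consists of the matrices whose $(a,b)$-entry is congruent to that of the identity modulo $p^{m'+j-i+(a-b)i}$. The exponent is at least $m'+j$ for $a>b$, and at least $m'+c$ for all $a,b$. So this conjugate lies in $H_0$. Since the $Y_a$ commute with $G$, Lemma~\ref{lem:nil} shows that $\fa^\nu$ kills $\Pi^{H_0}$ for $\nu=c_4p^{m'+j-i}$.

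Thus $\tau\fa^\nu$ kills the cohomology with coefficients modulo $\tau^e$, and so $\fa^\nu\mathsf L\subset\tau^{e-1}\mathsf L$. Finally $e>2l\nu$, so $e-1\geq l\nu+1$.
\end{proof}

\begin{thm}\label{thm:nonzero}
For $(m,N)$ as in Proposition~\ref{prop:exact}, we have $\mu(\Pi[\fa])\neq0$.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:exact}, $\mu(\Pi[\fa])=\mu(\Pi)/\fa\mu(\Pi)$. Suppose that this is zero. Fix generators $e_b$ of $\mu(\Pi)$. Each of them is a combination of the $Y_ae_{b'}$ with coefficients in $\tau^{-l}\cK^+$, for some $l\geq1$.

Let $Q$ be a Banach $\cK_L$-module, normed so that $\cK^+$ acts by operators of norm at most one. For $\varphi\in\Hom_\cK(\mu(\Pi),Q)$, put $\|\varphi\|=\max_b\|\varphi(e_b)\|$. Then $\max_a\|Y_a\varphi\|\geq|\tau|^l\|\varphi\|$. Iterating, we find for each $q\geq1$ a monomial $Y$ of degree $q$ with
\begin{equation}\label{eq:lower}
\|Y\varphi\|\geq|\tau|^{lq}\|\varphi\|.
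\end{equation}

Take $B$ from Proposition~\ref{prop:small}. Take $(m',N')$ large, with $N'\geq N$ and $m'=m+a\geq m$. Put $\cK'=\cK_{m',N'}$ and
\[
Q=\mathrm{Ind}_{\Gamma_{m'}}^{\Gamma_m}\cK'_L,
\]
with the induced lattice $Q^+$. We claim that $Q$ is a Banach $\cK_L$-module. Conjugation by $\Gamma_m$ is trivial on $\Gamma_{m'}/\Gamma_{m'+m}$, so $\Gamma_{m'}$ acts on $Q^+/\tau^{Np^{m'}}$ through $\theta_{m'}$. Moreover,
\[
\gamma_i^{p^a}-1\equiv p^a(\gamma_i-1)\pmod{p^{m'+m-1}}.
\]
Since $N<p^{m-1}$, this gives $\theta_{m'}(\gamma_i^{p^a})\equiv\chi_i^{p^a}$ modulo $\tau^{Np^{m'}}$. Hence $\beta_i^{p^a}=\gamma_i^{p^a}-\chi_i^{p^a}$ maps $Q^+$ into $\tau^{Np^{m'}}Q^+$. So the operators $\tau^{-Np^m}\beta_i$ are power-bounded, and their ordered monomials are uniformly bounded. This proves the claim.

Let $\mu'$ be the functor attached to $\cK'$. By Shapiro's lemma, \eqref{eq:rep} and Theorem~\ref{thm:phase},
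\[
\Hom_\cK(\mu(\Pi),Q)=\Hom_{\cK'}(\mu'(\Pi),\cK'_L)=\sH^{n-1}(B,\Pi,\cK'_L).
\]
This space is nonzero because $\mu'(\Pi)$ is nonzero and projective. The lattice $\mathsf L$ of Proposition~\ref{prop:small} spans it. This lattice is bounded: by Theorem~\ref{thm:phase} and \eqref{eq:comp}, a fixed power of $\tau$ carries it into the classes of cocycles with values in $Q^+$.

Take $0\neq\varphi\in\mathsf L$. For every monomial $Y$ of degree $b\nu$, Proposition~\ref{prop:small} gives $\|Y\varphi\|=O(|\tau|^{b(l\nu+1)})$. For large $b$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Restriction to open subgroups}
\begin{thm}\label{thm:local}
Let $H$ and $J$ be as in Theorem~\ref{thm:main}, and let $(m,N)$ be large in terms of them. Let $\pi$ and $\pi'$ be admissible $\F$-representations of $G$ with $\pi|_H\cong\pi'|_H$. Assume that an open subgroup of $I_K$ acts trivially on $\mu(\pi)$ and $\mu(\pi')$. Then, for some $b\geq1$,
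\[
\mu(\pi)^{\oplus b}\cong\mu(\pi')^{\oplus b}\quad\text{as modules over }\cK\otimes_{\F_p}\F[W_J].
\]
\end{thm}
\begin{proof}
Suppose first that $J$ is not compact. Conjugating by $\diag(1,\dots,1,J)$, we see that $H$ contains the root groups in the last row and the last column. These generate $\mathrm{SL}_n(K)$, so $H$ contains $G_J=\det^{-1}(J)$. The determinant identifies $\cM_C/G_J$ with $\bP_C\times(K^\times t_K/J)$. On the second factor, $D^\times$ acts through the reduced norm and $W_K$ acts through reciprocity \cite[\S II.2.1]{FS}. For large $m$, each component is therefore stable under $\Gamma_m\times W_J$. So $\cF_\pi\cong\cF_{\pi'}$ equivariantly for this group, and we may take $b=1$.

Now let $J\subseteq\cO_K^\times$. Replace $H$ by $H\cap\GL_n(\cO_K)$, and choose $x^0$ as in Lemma~\ref{lem:higgs}(iii). Take $B$ small and $(m,N)$ large. By uniqueness of the section, $V_{B,H}$ is stable under $\cG_J$. Hence the isomorphism $\pi|_H\cong\pi'|_H$ induces a $\cG_J$-equivariant isomorphism $\cF_\pi\cong\cF_{\pi'}$ on $[B/\Gamma_m]$. By Theorem~\ref{thm:phase} and \eqref{eq:rep}, we obtain
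\[
\Hom_\cK(\mu(\pi),Q)\cong\Hom_\cK(\mu(\pi'),Q).
\]
This isomorphism is natural in the Banach $\cK_L$-module $Q$, and it commutes with semilinear actions of $\cG_J$. By Yoneda's lemma it comes from an $\F$-linear, $\cG_J$-equivariant isomorphism $\Psi:\mu(\pi')_L\to\mu(\pi)_L$ of Banach $\cK_L$-modules.

Let $\mathcal H$ be the $E$-Banach space $\Hom_{\cK\otimes\F}(\mu(\pi'),\mu(\pi))$. Banach spaces over the discretely valued field $E$ have orthonormal bases for equivalent norms. So $\hot_E$ commutes with kernels and with invariants, and $\Psi\in(\mathcal H\hot_EL)^{\cG_J}$. An open subgroup of $I_K$ acts trivially on $\mathcal H$. Lemma~\ref{lem:field} therefore gives
\[
\Psi\in\mathcal H^{W_J}\hot_EC'.
\]
Isomorphisms form an open set, and the algebraic closure of $E$ is dense in $C'$. So there are a finite extension $E_1/E$ and an element of $\mathcal H^{W_J}\otimes_EE_1$ which is an isomorphism over $L$, and hence over $E_1$. Take $b=[E_1:E]$.
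\end{proof}

\section{Local--global compatibility}\label{sec:lgc}
In this section we compute the Galois action on $\mu(\pi(\rbar))$ and deduce the main theorem.

\subsection{The global Galois action}
The following lemma is a variant of the semisimplicity criteria of Boston--Lenstra--Ribet and Nekov\'a\v r; compare \cite{FN}.

\begin{lemma}\label{lem:blr}
There is a nonzero symmetric polynomial $\mathsf D$ in $n$ variables with the following property. Let $r$ be an irreducible $n$-dimensional representation of a group over an algebraically closed field of characteristic $0$. Let $\mathsf R$ be the Zariski closure of its image. Assume that $\mathrm{Lie}\,\mathsf R$ contains a semisimple element whose eigenvalues are not a zero of $\mathsf D$. Let $M$ be a finite-dimensional representation on which each $g$ is annihilated by the characteristic polynomial of $r(g)$. Then $M$ is a direct sum of copies of $r$.
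\end{lemma}
\begin{proof}
Choose $\mathsf D$ so that $\mathsf D(a)\neq0$ implies two conditions. First, the differences $a_i-a_j$ with $i\neq j$ are nonzero and distinct. Second, the orbit of $a$ under every transitive subgroup of $S_n$ spans the space of $n$-tuples.

The group $\mathsf R$ is reductive, and we may assume that $\diag(a)\in\mathrm{Lie}\,\mathsf R$. By the first condition, $\mathrm{Lie}\,\mathsf R$ is the sum of its diagonal part $\mathfrak t$ and of root spaces of $\GL_n$. So the derived group of $\mathsf R^0$ is a product of blocks $\mathrm{SL}_{n_i}$. The normalizer $\mathsf N$ of $\mathfrak t$ in $\mathsf R$ consists of monomial matrices and meets every component. By irreducibility it permutes the coordinates transitively. By the second condition, $\mathsf R$ contains the diagonal torus $T$. Each coset of $T$ in $\mathsf N$ contains matrices with distinct eigenvalues, so such matrices are dense in $\mathsf R$. Being semisimple, they are conjugate into $\mathsf N$.

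Replace the group by its Zariski closure in $\GL_n\times\GL(M)$. The hypothesis on $M$ persists. So the kernel of $r$ is unipotent, and $M^{\mathrm{ss}}$ is a representation of $\mathsf R$. Its $T$-weights are the coordinate characters, with a common multiplicity $b$. Let $g\in\mathsf N$ preserve the $i$-th coordinate line, and let $c$ be an eigenvalue of $g$ on the $i$-th weight space. Then $ct_i$ is an eigenvalue of the matrix $gt$ for every $t\in T$, which forces $c=g_{ii}$. Hence $M^{\mathrm{ss}}$ and $r^{\oplus b}$ have the same trace on $\mathsf N$, and therefore on $\mathsf R$. So they are isomorphic.

If $M$ is not semisimple, it has a subquotient which is a nontrivial first-order deformation of $r$. An element $g$ for which $r(g)$ has distinct eigenvalues acts semisimply on $M$, so the deformation has constant trace at $g$. By density its trace is constant everywhere. Since $r$ is irreducible, the deformation is trivial, which is a contradiction.
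\end{proof}

Let $\rbar$ be absolutely irreducible with $\pi(\rbar)\neq0$. The localization $\Pi=\cA_\fm$ is a direct summand of $\cA$. Admissible representations are artinian, so $\pi(\rbar)$ is the common kernel on $\Pi$ of finitely many elements of $\fm$. Thus Theorem~\ref{thm:nonzero} applies to $\pi(\rbar)$.

\begin{prop}\label{prop:typic}
For large $(m,N)$ there is a $W_K$-equivariant isomorphism
\[
\mu(\pi(\rbar))\cong\rhobar^\dagger\otimes_\F\cN,
\]
where $\cN$ is a nonzero finitely generated $\cK\otimes_{\F_p}\F$-module with trivial action of $W_K$.
\end{prop}
\begin{proof}
Let $\bT_\fm$ be the completed Hecke algebra acting on $C^\infty(\cS,W(\F)[1/p]/W(\F))_\fm$. By \cite{Lab,CH} and Carayol's lemma, $\rbar$ lifts to $r:G_F\to\GL_n(\bT_\fm)$, as in \cite[Proposition 3.4.4]{CHT}.

Put $\tld\Lambda=\Z_p[\![\Gamma_m]\!]$. Let $\tld P$ be the $\fm$-part of the chain complex of $\Sh_m$ with coefficients in $W(\F)[\![\Gamma_m]\!]$, and put $\tld H=H_{n-1}(\tld P)$. By \ref{S1}, we have $\tld P/p=P(\Pi)$, and $\bT_\fm$ acts continuously on $\tld H$. The group $G_F$ acts on $\tld H$ and on $\mu(\Pi)$, extending the action of $W_K$. Let $\xi\in\bT_\fm[G_F]$ satisfy $r^\dagger(\xi)=0$. We show that $\xi$ kills $\mu(\Pi)$.

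\emph{Step 1: $\xi\tld H$ is a torsion $\tld\Lambda$-module.} Fix an embedding $K\to\overline\Q_p$. Call $\cV$ \emph{generic} if its highest weight is regular and the Hodge--Tate weights in \ref{S2} at this embedding are not a zero of $\mathsf D$. For generic $\cV$, let $M$ be the image of the map
\[
\cV\otimes_{\tld\Lambda}\tld H\longrightarrow H_{n-1}(\cV\otimes_{\tld\Lambda}\tld P).
\]
It is a direct sum of eigenspaces $M_x$, indexed by points $x$ of $\bT_\fm$. Each $r_x$ lifts $\rbar$, so it is irreducible. By Sen's theorem, the Lie algebra of the Zariski closure of its image contains, over $C$, a semisimple element whose eigenvalues are the Hodge--Tate weights. (We apply $\dagger$ to these weights before testing them against $\mathsf D$.) By \ref{S3} and Chebotarev's theorem, Lemma~\ref{lem:blr} applies to $r_x^\dagger$ and $M_x$. So $\xi$ kills $M$.

Suppose that $\xi y$ is not torsion for some $y\in\tld H$. Then there is a cocycle $b:\tld P_{n-1}\to\tld\Lambda$ with $\lambda=b(\xi y)\neq0$. By what we have just shown, $\lambda$ acts as zero on every generic $\cV$. By the Harish-Chandra isomorphism, there is a nonzero central element $\zeta$ of the enveloping algebra of $\Gamma_m$ which kills every non-generic $\cV$. So the distribution $\zeta\lambda$ kills all polynomial functions on $\Gamma_m$. These are dense in the locally analytic functions, so $\zeta\lambda=0$. This is impossible, because the distribution algebra of a uniform group is a domain \cite[Theorem 4.5]{ST}.

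\emph{Step 2: reduction modulo $p$.} The inclusion of Ore domains $\Lambda_m\subset\cK$ extends to their skew fields of fractions. By Proposition~\ref{prop:exact}(i), the homology of $\Frac(\Lambda_m)\otimes P(\Pi)$ is concentrated in degree $n-1$; call it $\overline H$. The Ore localization $\tld\Lambda_{(p)}$ is a local domain with residue skew field $\Frac(\Lambda_m)$. Hence $\tld\Lambda_{(p)}\otimes\tld P$ is equivalent to a free module in degree $n-1$, whose reduction is $\overline H$. By Step 1, $\xi$ kills this free module, and so it kills $\overline H$. The projective module $\mu(\Pi)$ embeds in
\[
\Frac(\cK)\otimes_\cK\mu(\Pi)=\Frac(\cK)\otimes_{\Frac(\Lambda_m)}\overline H.
\]
So $\xi$ kills $\mu(\Pi)$.

Thus $\bT_\fm[G_F]$ acts on $\mu(\Pi)$ through its quotient $\mathrm M_n(\bT_\fm)$. It therefore acts on $\mu(\pi(\rbar))=\mu(\Pi)/\fm\mu(\Pi)$ through $\rbar^\dagger:\F[G_F]\twoheadrightarrow\mathrm M_n(\F)$. Morita equivalence gives the decomposition, and $\cN\neq0$ by Theorem~\ref{thm:nonzero}.
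\end{proof}

\subsection{Recovering the Galois representation}
\begin{lemma}\label{lem:cancel}
Let $\rho$ and $\rho'$ be $n$-dimensional $\F$-representations of a finite group $\Sigma$. Let $\cN\neq0$ and $\cN'$ be finitely generated modules over a noetherian $\F$-algebra $R$. If $\rho\otimes_\F\cN\cong\rho'\otimes_\F\cN'$ as $R[\Sigma]$-modules, then $\rho\cong\rho'$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a finite-dimensional representation of $\Sigma$. Put $b=\dim\Hom_\Sigma(\sigma,\rho)$ and $b'=\dim\Hom_\Sigma(\sigma,\rho')$. Applying $\Hom_\Sigma(\sigma,-)$ gives $\cN^b\cong\cN'^{b'}$. Forgetting $\Sigma$ gives $\cN^n\cong\cN'^n$. Hence $\cN^{nb}\cong\cN^{nb'}$. A surjective endomorphism of a noetherian module is injective, so $b=b'$. By a theorem of Auslander \cite{Bon}, a finite-dimensional module is determined by the dimensions of the spaces of homomorphisms into it from all finite-dimensional modules.
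\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $(m,N)$ large for $H$, $J$ and both sets of global data. By Proposition~\ref{prop:typic},
\[
\mu(\pi(\rbar))\cong\rhobar^\dagger\otimes\cN,\qquad\mu(\pi(\rbar'))\cong\rhobar'^\dagger\otimes\cN',
\]
with $\cN\neq0$. In particular, an open subgroup of $I_K$ acts trivially on both modules. Apply Theorem~\ref{thm:local} to $\pi(\rbar)^{\oplus a}$ and $\pi(\rbar')^{\oplus a'}$. We obtain a $W_J$-equivariant isomorphism of $\cK\otimes\F$-modules
\[
\rhobar^\dagger\otimes\cN^{ab}\cong\rhobar'^\dagger\otimes\cN'^{a'b}.
\]
The group $W_J$ acts through a finite quotient, so Lemma~\ref{lem:cancel} gives $\rhobar^\dagger|_{W_J}\cong\rhobar'^\dagger|_{W_J}$. The operation $\dagger$ is invertible and is the same for both sets of data. Hence $\rhobar|_{W_J}\cong\rhobar'|_{W_J}$.
\end{proof}

Corollary~\ref{cor:main} follows by taking $J=K^\times$, $J=\cO_K^\times$ and $J=1+\varpi_K^b\cO_K$ in turn. For (i) we also use that $W_K$ is dense in $G_K$.

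\end{document}
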